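\documentclass[11pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem*{mainest}{Main Estimate}

\newcommand{\tO}{\widetilde O}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\NN}{\mathcal N}
\DeclareMathOperator{\gen}{genus}
\DeclareMathOperator{\Ent}{Ent}
\numberwithin{equation}{section}

\begin{document}

\title{Pants decompositions of arbitrary surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed hyperbolic surface of genus $g$ has a pants decomposition of total length at most $C_\varepsilon g^{7/6+\varepsilon}$. This matches the lower bound of Guth, Parlier and Young for random surfaces, so $7/6$ is the correct exponent both for random surfaces and in the worst case. We prove corresponding bounds for Riemannian metrics and for surfaces glued from equilateral triangles.
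\end{abstract}

\maketitle

A closed orientable surface of genus $g\ge2$ falls into $2g-2$ pairs of pants when it is cut along a maximal family of disjoint, essential, non-isotopic simple closed curves. If the surface has a metric, its \emph{total pants length} is the infimum over these families of the sum of the lengths of the curves. In this paper we find the exponent with which the largest total pants length of a hyperbolic surface grows with the genus.

Bers \cite{Bers} showed that the total pants length of a hyperbolic surface is bounded in terms of its genus. The estimate of Buser and Sepp\"al\"a \cite{BSep} for the longest curve gives the bound $Cg^2$, and Parlier \cite{Par} recently lowered this to $C(g\log g)^{3/2}$. As for lower bounds, the surfaces of Buser and Sarnak \cite{BSar} have total pants length at least $cg\log g$. Guth, Parlier and Young \cite{GPY} proved that a Weil--Petersson random surface has total pants length at least $g^{7/6-\varepsilon}$, with probability tending to $1$. Parlier asks where between $7/6$ and $3/2$ the true exponent lies. Our main theorem answers this.

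\begin{theorem}\label{thm:hyp}
For every $\varepsilon>0$ there is a constant $C_\varepsilon$ such that every closed hyperbolic surface of genus $g$ has total pants length at most $C_\varepsilon g^{7/6+\varepsilon}$.
\end{theorem}

Together with \cite{GPY}, this shows that the supremum of the total pants length over moduli space is $g^{7/6+o(1)}$. It also shows that a random surface has total pants length $g^{7/6+o(1)}$ with probability tending to $1$.

The proof is combinatorial and applies to other metrics. Theorem~\ref{thm:hyp} is the case $A=4\pi(g-1)$ of the following result.

\begin{theorem}\label{thm:gen}
A closed orientable Riemannian surface of genus $g\ge2$ and area $A$ has total pants length at most $C_\varepsilon g^{2/3+\varepsilon}A^{1/2}$. A closed orientable surface of genus $g\ge2$ glued from $N$ unit equilateral triangles has total pants length at most $C_\varepsilon g^{1/6+\varepsilon}N$.
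\end{theorem}

So the exponent in the second theorem of \cite{GPY}, a lower bound $N^{7/6-\varepsilon}$ for random gluings of $N$ triangles, is sharp as well.

Here is where the exponent comes from. There are roughly $n^n$ trivalent ribbon graphs of Euler characteristic $-n$. Each carries roughly $K^{3n}$ multicurves with $K$ strands along each edge. Thus, by stretching lengths by a factor $K$, we can hope to dictate the shape of a subsurface of Euler characteristic $-3n\log K/\log n$, and no more. Our main estimate says that, for a suitable $K$, this can nearly be achieved for every graph and every desired shape. The double of a graph has a short pants decomposition. To turn a surface into a double we must dictate half of it, which should cost a factor $n^{1/6}$.

Three devices turn this count into a proof. First, by regluing a small part of an arbitrary surface, we make it a connected sum of pieces that are each uniformly random, although they are far from independent. Second, we use one random piece to convert the entropy of multicurves on other pieces into a prescribed subsurface. Third, we run the construction forwards and backwards at once, so that nearly all of the surface is stretched, and put to use, at every step.

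As in \cite{BPS,Par}, we replace the surface by a graph and first look for $g$ curves that make it planar. The passage from these curves to a pants decomposition is due to Balacheff, Parlier and Sabourau \cite{BPS}. Other borrowed tools are credited where they appear.

We do not know whether the factor $g^\varepsilon$ can be removed. Our results concern the sum of the lengths, and we make no claim about the longest curve.

\vskip5pt

Section 1 sets up a calculus of one-vertex ribbon graphs. Section 2 proves the main estimate, and Section 3 uses it to produce a double. Section 4 deduces the theorems.\\

\noindent{\bf Notation:} We fix $\varepsilon>0$ and take $g$ large. Implied constants may depend on $\varepsilon$. Logarithms are natural, and $\Ent$ is Shannon entropy. We write $\tO(x)$ for a quantity at most $x(\log g)^{O(1)}$, and we put
$$\lambda=\lceil\exp((\log\log g)^2)\rceil .$$

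\section{Ribbon graphs and diagrams}

\subsection{Ribbon graphs}

A ribbon graph $G$ thickens to an oriented surface $S(G)$, with a disk for each vertex and a band for each edge. The boundary circles of $S(G)$ are the \emph{faces} of $G$. The genus of $G$ is the total genus of $S(G)$, and $|G|$ is the number of edges. Edges have length $1$ unless other lengths are given.

The \emph{length} of a curve or graph embedded in $S(G)$, with its vertices in the disks, is the sum of the lengths of the bands it runs through, counted with multiplicity. An embedded graph $\Gamma$ is itself a ribbon graph with edge lengths, and we identify $S(\Gamma)$ with a thin neighborhood of $\Gamma$.

To \emph{blow up} a graph is to replace its vertices of degree more than three by trivalent trees of length zero. The \emph{core} of a graph is obtained by removing leaves repeatedly, discarding isolated points and circles, and suppressing vertices of degree two.

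A graph is \emph{reduced} if each component has one face. Deleting an edge lowers the genus by at most one. Deleting an edge that borders two different faces changes neither the genus nor the number of components. Every graph has a reduced spanning subgraph of the same genus which contains a given spanning forest: contract the forest, and delete such edges as long as possible.

A \emph{cut system} of $G$ is a family of $\gen(G)$ disjoint simple closed curves in $S(G)$ whose union separates no component. If disjoint graphs in $S(G)$ have genera adding up to $\gen(G)$, then cut systems for them combine into one for $G$.

\begin{lemma}\label{lem:comp}
Let $G$ be connected of total length $L$, and let $\Gamma\subset S(G)$ be reduced of length $\ell$. There is a connected reduced graph $\Gamma'\subset S(G)$, disjoint from $\Gamma$, of genus $\gen(G)-\gen(\Gamma)$ and length at most $L+2\ell$. It can be joined to each component of $\Gamma$ by an edge of length zero.
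\end{lemma}

\begin{proof}
Draw $G$ transversally to $\Gamma$, so that it meets every component of $\Gamma$ and all crossings lie in the disks. Let $\NN$ be a thin neighborhood of $\Gamma$. Each component of $\NN$ has one boundary circle. Cap off $S(G)$ and replace these components by disks. The result is a connected surface of the required genus, which the graph $(G\setminus\NN)\cup\partial\NN$ cuts into disks. Take a connected reduced spanning subgraph of the same genus.
\end{proof}

Note that $\Gamma'$ can be chosen to omit any one edge of $\partial\NN$, since that edge borders two different faces.

\subsection{Drawing one diagram in another}

A \emph{diagram} with $n$ loops is a perfect matching of the \emph{ends} $1,\dots,2n$. We view it as a one-vertex ribbon graph, with a base point on the boundary between the last end and the first. The product $WW'$ is the concatenation, and the mirror image $\overline W$ is $W$ read backwards. Products of reduced diagrams are reduced. The \emph{handle} $H$ is the diagram with two interlaced loops.

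We write $W\to_D W'$ if $S(W)$ contains simple loops at the base point, disjoint elsewhere and each of length at most $D$, whose ends are arranged as in $W'$. When such relations are composed, the constants multiply. When they are applied to different factors of a product, the constant is the largest of those involved. If $W'$ is a subdiagram of $W$, then $W\to_1W'$.

For a ribbon graph $G$, we let $[G]$ denote any diagram obtained as follows. Contract a spanning tree in each component, open each resulting vertex at a corner, and concatenate.

A \emph{$q$-edit} of a diagram deletes at most $q$ loops, cuts the sequence of ends into at most $q$ blocks and permutes them, and inserts at most $q$ loops. If $G$ has $v$ vertices, then $[G]$ is an $O(v)$-edit of any diagram obtained by opening and concatenating all the vertices of $G$, with no contraction. Edits can be paid for with handles.

\begin{lemma}\label{lem:edit}
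If $W'$ is a $q$-edit of $W$ and $q\ge2$, then $WH^\kappa\to_DW'$ with $\kappa=O(q\log q)$ and $D=O(\log^2q)$.
\end{lemma}

\begin{proof}
Each inserted loop can be taken from a handle, and its ends treated as two more blocks. So it is enough to permute blocks. We use a divide-and-conquer sort, as in \cite{PS}.

Attach $\kappa$ handles along the right side of a rectangle. Say that a permutation has cost $(\kappa,D)$ if it is realized in this surface by disjoint strands from bottom to top, each of length at most $D$. Under composition, costs add. A one-holed torus contains two disjoint arcs with interlaced ends, so exchanging an initial block of strands with the remaining block costs $(1,O(1))$.

Two permutations side by side cost $(\kappa_1+\kappa_2+2,\ \max(D_1,D_2)+O(1))$. Indeed, we exchange the two blocks, permute the block now on the right, exchange again, and permute the other block.

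Given $q$ strands colored $0$ and $1$, we can sort them by color by sorting the two halves and then exchanging the two middle blocks. By recursion this costs $(O(q),O(\log q))$. For a general permutation, we color the strands according to the half in which they must end, sort by color, and recurse on the halves. This costs $(O(q\log q),O(\log^2q))$. Finally, replace each strand by parallel copies, one for each end in its block, and attach the bands of $W$ to the bottom of the rectangle.
\end{proof}

Let $K\ge1$ and $n\ge\sqrt g$. We write $W\sim_KW'$ \emph{at size $n$} if
$$WH^\kappa\to_DW'\quad\text{and}\quad W'H^\kappa\to_DW,\qquad\text{with }\kappa=\tO(n/\lambda),\quad D=K\lambda^{O(1)} .$$
We omit $K$ when it is $\lambda^{O(1)}$. The following rules hold.
\begin{enumerate}[(a)]
\item If $W'$ is an $\tO(n/\lambda)$-edit of $W$, then $W\sim W'$.
\item If $W\sim_KW'$ and $W'\sim_{K'}W''$, then $W\sim_{KK'}W''$.
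\item If $W_i\sim_KW_i'$ at size $n_i$, then $\prod W_i\sim_K\prod W_i'$ at size $\sum n_i$.
\item If $W\sim_KW'$, then their genera differ by $\tO(n/\lambda)$.
\end{enumerate}
For (c), distribute the handles among the factors using Lemma~\ref{lem:edit}. All our sizes will be $O(g)$. The rules change the implied constants, so we apply them only a bounded number of times in succession. The exception is Proposition~\ref{prop:mirror}, where we count the steps.

\subsection{Changing the graph}

The point of the next lemma is that it loses only one factor of $K$, and that the number of handles does not depend on $K$.

\begin{lemma}\label{lem:change}
Let $G$ and $G'$ be graphs with $\tO(n)$ edges in a closed connected surface, each of which cuts it into disks. If they are transverse and cross $\tO(Kn)$ times, then $[G]\sim_K[G']$ at size $n$.
\end{lemma}

\begin{proof}
By symmetry it is enough to draw $[G']$ in $[G]H^\kappa$. We may assume that the genus is positive, since otherwise $[G']$ can be drawn in a disk.

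Blow up both graphs, and subdivide them so that no edge has more than $K$ crossings. We add the new edges to the chosen spanning trees, so the diagrams do not change. Replace $G$ by a reduced subgraph of the same genus containing its tree. Cut each of the two trees into $\tO(n/\lambda)$ subtrees with at most $\lambda$ vertices. Contract these subtrees by sliding the adjacent edges along them, first in $G$ and then in $G'$. Now both graphs have $\tO(n/\lambda)$ vertices, and each edge of $G'$ crosses $G$ at most $O(K\lambda^2)$ times.

Put a small disk around every vertex of $G$ and $G'$. Isotope $G'$ by sliding each crossing along its edge of $G$ into one of these disks. Outside the disks, $G\cup G'$ is a family of disjoint arcs. Push the inessential arcs into the disks. The others are parallel to edges of an ideal triangulation $\Delta\supset G$ whose vertices are those of $G$ and $G'$. By Euler's formula, $\Delta$ has $\tO(n)$ edges. We have $G'\subset S(\Delta)$, and each edge of $G'$ runs through $O(K\lambda^2)$ bands.

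Since $G$ has one face, the dual graph of $\Delta$ has a spanning tree that does not cross $G$. Cut this tree into $\tO(n/\lambda)$ subtrees with at most $\lambda$ vertices. Let $G^+$ consist of the edges of $\Delta$ that cross none of the subtrees, together with a small loop at each vertex of $G'$, bounding an open disk that misses $G'$. By Euler's formula again, $G^+$ has $\tO(n/\lambda)$ more edges than $G$.

We obtain $S(G^+)$ by making a small hole in each complementary region of $G^+$, away from $G'$. Length in $S(G^+)$ counts crossings with the arcs that join these holes and are dual to the edges. Each region consists of at most $\lambda$ triangles, so a band of $\Delta$ meets $O(\lambda)$ of these arcs. Hence each edge of $G'$ has length $O(K\lambda^3)$ in $S(G^+)$.

Open and concatenate the vertices of $G^+$, using the corner inside the small loop at each vertex of $G'$. Call the resulting diagram $W$. On the surface, this operation attaches a thickened star to the boundary. Each vertex of $G'$ can be moved along the star to the base point without meeting the rest of $G'$. Thus $W\to_{O(K\lambda^3)}W'$, where $W'$ is a concatenation of the vertices of $G'$. Now $W$ is an $\tO(n/\lambda)$-edit of $[G]$, and $[G']$ is such an edit of $W'$. Lemma~\ref{lem:edit} finishes the proof.
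\end{proof}

\begin{lemma}\label{lem:extract}
Suppose that $G$ and $\Gamma\subset S(G)$ both have $\tO(n)$ edges and $\tO(n/\lambda)$ components, and that $\Gamma$ has length $\tO(Kn)$. Then $[G]\sim_K[\Gamma]U$ at size $n$, where $U$ is a reduced diagram of genus $\gen(G)-\gen(\Gamma)$.
\end{lemma}

\begin{proof}
Joining the components of $G$ by a star, we may assume that $G$ is connected. A graph of length $\ell$ in $S(G)$ crosses a suitable blow-up of $G$ at most $2\ell$ times: draw the blow-up along the rims of the disks and the sides of the bands. So Lemma~\ref{lem:change} applies to connected graphs of full genus in $S(G)$, with length in place of crossings.

Let $\Gamma_0\subset\Gamma$ be a reduced subgraph of the same genus containing the chosen forest. After joining the components by a star, the previous paragraph gives $[\Gamma]\sim[\Gamma_0]$. Apply Lemma~\ref{lem:comp} to $\Gamma_0$, and join $\Gamma'$ to each component of $\Gamma_0$. Remove leaves and suppress vertices of degree two in $\Gamma'$. We get a connected graph $G'$ of full genus, with $\tO(n)$ edges and length $\tO(Kn)$. Hence $[G]\sim_K[G']$, and $[G']$ is an $\tO(n/\lambda)$-edit of $[\Gamma_0][\Gamma']$.
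\end{proof}

We will twice use the following construction. Partition the edges of $G$ into sets $E_1,\dots,E_m$. Let $\NN_0\subset\NN_1\subset\cdots$ be strictly nested neighborhoods of the spanning subgraphs with edge sets $E_1\cup\dots\cup E_j$. The $j$th \emph{layer} is the ribbon graph whose vertices are the circles of $\partial\NN_{j-1}$ and whose edges are those of $E_j$. We draw it in $S(G)$ by slitting each circle into a path and keeping the parts of the edges of $E_j$ outside $\NN_{j-1}$. These drawings are disjoint, and their total length is $O(m|G|)$.

\begin{lemma}\label{lem:split}
Let $W$ be a reduced diagram with $\tO(n)$ loops and genus $h_1+\dots+h_m$, where $m\le\lambda$. Then $W\sim W_1\cdots W_m$ at size $n$, with $W_j$ reduced of genus $h_j$.
\end{lemma}

\begin{proof}
If $W'$ is a proper reduced subdiagram of $W$, then two of the other loops are interlaced along the face of $W'$, since otherwise these loops would add no genus. Adding the two loops gives a reduced diagram of genus one more. So $W$ has nested reduced subdiagrams of genera $h_1+\dots+h_j$. The corresponding layers have one vertex, one face and $2h_j$ edges. Apply Lemma~\ref{lem:extract} to their union.
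\end{proof}

The proof also shows that we can change the genus of a reduced diagram by $\tO(n/\lambda)$ without leaving its $\sim$ class, by deleting pairs of loops or by appending handles.

\section{Finding a prescribed diagram}

Choose $\eta\in(0,1/2)$ and then an integer $k$ so that
$$\frac1{6-10\eta}<\frac16+\varepsilon,\qquad 3\log k-5\ge(3-\eta)\log(4k+1).$$
From now on,
$$r=\lceil(\log\log g)^3\rceil,\quad K=(4k+1)^r,\quad T=\lceil(\log g)^{9/10}\rceil,\quad J=\lceil(\log g)^{1/5}\rceil .$$
Note that $\lambda=K^{o(1)}$ and $K=g^{o(1)}$. This section is devoted to the following statement.

\begin{mainest}
Let $W$ be a reduced diagram with $n$ loops, where $g/\lambda^3\le n\le2g$. Let $Y$ be any reduced diagram with
$$|Y|\le(3-5\eta)\,n\,\frac{\log K}{\log g}.$$
Then $W\sim_KYU$ at size $n$, for some reduced diagram $U$ with $n-|Y|$ loops.
\end{mainest}

Below, $N$ is an even integer with $g/\lambda^5\le N\le2g$. A \emph{uniform diagram} is a uniformly random matching of $1,\dots,2N$.

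\subsection{Making the pieces random}

A single random permutation can randomize many pieces at once.

\begin{lemma}\label{lem:random}
Let $W$ be reduced with $\lambda N$ loops. There are uniform diagrams $X_1,\dots,X_\lambda$, not necessarily independent, such that $W\sim X_1\cdots X_\lambda$ at size $\lambda N$ with probability $1-O(N^{-1/3})$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:split}, $W\sim W_1\cdots W_\lambda$, with each $W_j$ reduced and $|W_j|=N$. Write $(c,\alpha)$ for the ribbon graph on the ends $1,\dots,2N$ whose vertices are the cycles of the permutation $c$ and whose edges are given by the involution $\alpha$. Its faces correspond to the cycles of $\alpha c$.

Fix a $2N$-cycle $c^*$. Choose $\alpha_1,\alpha_2,\dots$ in turn so that $(\alpha_{j-1}\cdots\alpha_1c^*,\alpha_j)$ is isomorphic to $W_j$. This is possible because $W_{j-1}$ has one face, so that $\alpha_{j-1}\cdots\alpha_1c^*$ is a single cycle.

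For any permutation $c$, define a ribbon graph $G(c)$ as follows. Its vertices are the cycles of $c$, with each symbol $x$ replaced by the block of ends $(x,1),\dots,(x,\lambda)$. Its edges join $(x,j)$ to $(\alpha_jx,j)$. Partition the edges according to $j$. Following the boundary from block to block, we find by induction that the $j$th layer is $(c_{j-1},\alpha_j)$, where $c_j=\alpha_j\cdots\alpha_1c$. In particular $[G(c^*)]\sim W_1\cdots W_\lambda$, by Lemma~\ref{lem:extract}.

Now take $c$ uniformly at random. Then every $c_j$ is uniform. Let $v_j$ be its number of cycles. Since $\EE v_j=O(\log N)$, we have $\sum v_j\le\sqrt N$ with probability $1-O(N^{-1/3})$. Define $X_j$ by opening the vertices of $(c_{j-1},\alpha_j)$ at random corners and concatenating them in random order. By symmetry, the resulting order of the ends is uniform, so $X_j$ is a uniform diagram.

The graphs $G(c)$ and $G(c^*)$ differ by a rearrangement of $2N$ blocks, so $[G(c)]$ is an $O(N)$-edit of $[G(c^*)]$. The $j$th layer has genus at least $(N-v_{j-1}-v_j)/2$, while $G(c)$ has genus at most $\lambda N/2$. When $\sum v_j\le\sqrt N$, Lemma~\ref{lem:extract} and an edit therefore give $[G(c)]\sim X_1\cdots X_\lambda U$ with $|U|=O(\sqrt N)$. One more edit removes $U$.
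\end{proof}

\subsection{Random multicurves}

Next we show that a uniform diagram contains a very large variety of small diagrams.

\begin{lemma}\label{lem:source}
There are an integer $p=\Theta(N/T)$ and a random process with $r$ rounds, starting from a uniform diagram $X$, of the following kind. Round $t$ first produces data $F_t$, which include $X$, all earlier rounds, and a partition of $\{1,\dots,2p\}$ into $p$ inputs and $p$ outputs. It then produces a bijection $\pi_t$ from the inputs to the outputs, and hence a diagram $V_t$ with $p$ loops. Moreover:
\begin{enumerate}[(i)]
\item $X\sim_KV_1\cdots V_rU$ at size $N$, for some reduced $U$;
\item given $F_t$, each $\pi_t(x)$ has at most $e^T$ possible values;
\item $\Ent(\pi_t\mid F_t)\ge(3\log k-4)N$.
\end{enumerate}
\end{lemma}

\begin{proof}
We construct trivalent graphs $G_0,\dots,G_r$, each in the thickening of the previous one. The graph $G_0\subset S(X)$ is obtained by replacing the vertex of $X$ by a cycle through the $2N$ ends, so $\chi(G_0)=-N$. Label its vertices at random by $1,\dots,2N$. Round $t$ has five steps. All choices other than the weights are made by a fixed rule.

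\begin{enumerate}[1.]
\item Delete, one at a time, edges of $G_{t-1}$ lying on a cycle with at most $2T$ edges, until no such cycle is left. Let $j$ be the number of deleted edges. Discard what remains of the components of $G_{t-1}$ with fewer than $\lambda$ vertices. Such a component with $v$ vertices has already lost at least $v/10$ edges, because a graph with $v$ vertices and at least $1.4v$ edges has a cycle of length $O(\log v)$. Remove leaves repeatedly, and discard components with no trivalent vertex. The resulting graph $G^\circ$ satisfies $\chi(G^\circ)\le\chi(G_{t-1})+O(j)$.

\item Give each edge of the core of $G^\circ$ an independent uniform weight in $\{2k,2k+2,\dots,4k\}$. The weights are even and satisfy the triangle inequalities, so they are the numbers of strands of a multicurve $\gamma\subset S(G^\circ)$ without backtracking. Each component of $\gamma$, and each face of $G^\circ$, runs through more than $2T$ bands. So there are $O(N/T)$ of each.

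\item Choose a set $E$ of $O(N/T)$ edges of $G^\circ$ whose removal cuts $\gamma$ into arcs, each running through at most $T$ bands. The graph $G^\circ\setminus E$ has $O(N/T)$ faces. We add $O(N/T)$ edges to $E$ so that $G^\circ\setminus E$ becomes reduced.

\item Let $\NN=S(G^\circ\setminus E)$. Each component of $\NN$ has one boundary circle, so $(G_{t-1}\setminus\NN)\cup\partial\NN$ is connected within each component of $S(G_{t-1})$. In each of the at most $2N/\lambda$ components not discarded for being small, choose a spanning tree of this graph, with the ends of the arcs among its vertices. We let the trees depend only on the earlier rounds, on $E$, and on the weights along $E$. Let $\Gamma_t$ be the union of the trees and the arcs. Add one component of trivial loops, so that $V_t=[\Gamma_t]$ has a fixed number $p=\Theta(N/T)$ of loops.

\item Cutting $S(G^\circ)$ along $\gamma$ leaves a hexagon at each trivalent vertex, together with strips. So the cut surface consists of annuli and the thickening of a trivalent graph $Z$, which has the same vertices as the core of $G^\circ$. Delete the $O(N/T)$ edges of $Z$ that run through a band of $E$, and let $G_t$ be the core of what is left. It is disjoint from $\Gamma_t$.
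\end{enumerate}

The input of a loop of $V_t$ is its first end. The new data in $F_t$ are $E$, the weights along $E$, and the set of inputs. These determine which point of $\partial\NN$ corresponds to which end of $V_t$.

The graph $G_t$ runs through each band of $G_{t-1}$ at most $4k+1$ times, and $\Gamma_t$ does so $O(1)$ times. So the disjoint graphs $\Gamma_1,\dots,\Gamma_r$ have total length $O(KN)$ in $S(X)$. They have $O(rN)$ edges and $O(rN/\lambda)$ components, and (i) follows from Lemma~\ref{lem:extract}. An arc with a given first end has $O(2^T)$ possible second ends, which gives (ii).

As $G^\circ$ has no cycle with at most $2T$ edges, the route of an arc is determined by its two ends. Hence $F_t$ and $\pi_t$ determine all the weights. The new data in $F_t$ take at most $e^{3N}$ values, so
$$\Ent(\pi_t\mid F_t)\ge3\,\EE[-\chi(G^\circ)]\log(k+1)-3N .$$
Each round raises $\chi$ by at most $O(j+N/T)$, and $r^2=o(T)$. So (iii) will follow once we show that $\EE j=O(rN/T)$ in every round.

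Consider graphs whose vertices lie in $\{1,\dots,2N\}$, where each vertex has three numbered slots in cyclic order and the edges form a partial matching of the slots. Give such a graph $F$ the mass $\mu(F)=N^{-|F|}$. We need three counts.

First, the total mass of all graphs is $e^{O(N)}$, since at most $2^{8N}(6N)^i$ of them have $i$ edges.

Second, the graphs containing a subdivision of a given trivalent graph $F$ have total mass at most $e^{O(N)}\mu(F)$. Indeed, there are at most $2^{5N}(12N)^i$ subdivisions with $i$ new vertices, each has $i$ more edges than $F$, and the first count takes care of the remaining edges.

Third, a given $Z$ arises in step 5 from at most $N^{O(N/T)}$ cores. To see this, draw one arc across each edge of the core of $G^\circ$. The multicurve $\gamma$ cuts these arcs into $O(N)$ segments. Record the number of annuli, and the number of segments crossing each edge of $Z$ and each annulus. This gives $e^{O(N)}$ possibilities. For each of the $O(N/T)$ components of $\gamma$, record one pair of segment ends that are glued across it. These records determine the surface with its arcs and labelled hexagons, and therefore the core.

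The graph $G_0$ is uniformly distributed over $(2N-1)!\,(2N-1)!!$ graphs with $3N$ edges. In each round we pass to the core of a subgraph, then to $Z$, and then again to the core of a subgraph. By induction, the second and third counts give
\begin{equation}\label{eq:density}
\PP(G_t=F)\le N^{O(rN/T)}\mu(F)\qquad(0\le t\le r).
\end{equation}

Suppose that step 1 deletes $j$ edges from $F$. Record the graph left after these deletions, and the set consisting of one slot of each deleted edge. For each such slot, record the sequence of at most $2T$ left and right turns leading around the short cycle to the other slot. We recover $F$ by repeatedly restoring any edge whose sequence can be followed. So these graphs have total mass at most $e^{O(N)}(e^{2T}/N)^j\le e^{O(N)}N^{-j/2}$. With \eqref{eq:density}, this gives $\EE j=O(rN/T)$.
\end{proof}

\subsection{Spending the entropy}

We now string loops of the diagrams $V_t$ together, using one more uniform diagram as the connecting material. A string that has gathered entropy a little more than $\log g$ can be made to end where we like.

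\begin{lemma}\label{lem:steer}
Let $X_0,\dots,X_J$ be independent uniform diagrams, and let $Y$ be a fixed diagram with $|Y|\le(3-4\eta)JN\log K/\log g$. Then
$$X_1\cdots X_JX_0\sim_KY^-U$$
at size $N$, where $U$ is reduced, $Y^-$ is a subdiagram of $Y$, and $\EE(|Y|-|Y^-|)=\tO(N/\lambda)$.
\end{lemma}

\begin{proof}
The statement depends only on the joint law of the $X_j$. We run the process of Lemma~\ref{lem:source} independently on $X_1,\dots,X_J$, obtaining $F_t^j$, $\pi_t^j$ and $V_t^j$. We will build $X_0$ from the outcome, and check that it is uniform and independent of $X_1,\dots,X_J$. The rounds are treated in order, and we drop $t$ from the notation.

\emph{The schedule.} Imagine revealing the values of $\pi=\pi^j$ at inputs $x_1,\dots,x_p$ taken in uniformly random order. Put
$$h_i=\Ent\bigl(\pi(x_i)\mid F^j,\ x_1,\dots,x_i,\ \pi(x_1),\dots,\pi(x_{i-1})\bigr).$$
By symmetry and (ii), $T\ge h_1\ge\dots\ge h_p$. By the chain rule and (iii), $\sum h_i\ge(3\log k-4)N$.

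Fix a constant $Q$ with $3pT/Q\le N/2$, and let $s=\lfloor p/Q\rfloor$. The round has one \emph{phase} for each $a\ge1$ with $(a+1)s\le p$ and $h_{as}\ge T/Q$. There are at most $Q$ phases, and
$$\sum_ash_{as}\ge\sum_ih_i-2sT-pT/Q\ge(3\log k-4.5)N .$$
In phase $a$ we form $\lfloor J/d_a\rfloor$ disjoint \emph{groups} of $d_a$ indices $j$, where
$$d_a=\lceil(1+\eta)\log g/h_{as}\rceil=\Theta((\log g)^{1/10}).$$
Each group is assigned $s$ loops of $Y$. Over all rounds, the number of loops that can be assigned is at least
$$\frac{rJN(3\log k-5)}{(1+\eta)\log g}\ge(3-4\eta)JN\frac{\log K}{\log g}.$$
We pad $Y$ with loops, to be ignored at the end, so that all the assignments are filled. Let $V$ be the product of all the $V_t^j$. We call the ends of $V$ and of $Y$ \emph{sites}. There are at most $4rJp$ sites.

\emph{The strings.} Treat the phases, and the groups in each phase, in order. An input or output is \emph{free} if it is not part of a revealed value. Number the members of the current group $1,\dots,d$. Choose independently and uniformly at random
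\begin{itemize}
\item an injection $\sigma_0$ from the first ends of the $s$ assigned loops to the free inputs of $\pi^1$;
\item for $1\le l<d$, a bijection $\sigma_l$ from the free outputs of $\pi^l$ to the free inputs of $\pi^{l+1}$.
\end{itemize}
For $i=1,\dots,s$ in turn, the $i$th \emph{string} starts at the first end of the $i$th loop and follows $\sigma_0,\pi^1,\sigma_1,\dots,\pi^d$. It reveals the values it uses, and it ends at an output $y_i$. For indices $j$ in no group of the phase, we reveal $s$ values at random free inputs.

The \emph{history} consists of the $F^j$, the revealed values, and all the maps $\sigma$ chosen so far. Given the history, the $\pi^j$ are independent, and each has its conditional law given $F^j$ and its own revealed values. On the other hand, suppose that we fix all the $(F^j,\pi^j)$ first and expose the maps $\sigma$ only as needed. Then each input that we meet is uniform among the free ones. So the orders in which the $\pi^j$ are revealed are uniform, and they are independent of each other and of the $(F^j,\pi^j)$.

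\emph{The end of a string is nearly uniform.} We claim that the law of $y_i$, given the history before the $i$th string, has expected total variation distance at most $1/\lambda$ from the uniform law on the free outputs of $\pi^d$. The proof is a collision estimate, as for the leftover hash lemma \cite{ILL}.

The conditional probability of the route taken by the string is $\exp(-I_1-\dots-I_d)$, where $e^{-I_l}$ is the conditional probability of the value of $\pi^l$ that it uses. By the previous paragraph, the $I_l$ are unconditionally independent, with mean $h_{(a-1)s+i}\ge h_{as}$. By (ii), $\PP(I_l>T+x)\le e^{-x}$, so truncating $I_l$ at $2T$ lowers its mean by at most $e^{-T}$. Hoeffding's inequality gives
$$\beta:=\PP\Bigl(\sum I_l<(1+\eta/2)\log g\Bigr)\le\exp(-c(\log g)^{1/10})$$
for a constant $c>0$.

Let $m$ be the number of free outputs, so that $s\le m\le g$. Let $f(y)$ be the probability, given the history, that $y_i=y$ and $\sum I_l\ge(1+\eta/2)\log g$. To bound $\EE\sum f(y)^2$, take two conditionally independent samples of $(\pi^1,\dots,\pi^d)$ and follow the string in both. Identical routes contribute at most $g^{-1-\eta/2}$.

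Suppose instead that the routes first differ at $\pi^l$. If $l=d$, they have different ends. If $l<d$, we average over the unused part of $\sigma_l$, which is uniform and independent of both samples and of the other maps. It sends the two outputs to a uniform pair of distinct free inputs. The remaining steps act on pairs by a bijection, so only $m$ pairs lead to equal ends. This case therefore contributes at most $1/(m-1)$.

Since $\EE\sum f(y)=1-\beta$, the Cauchy--Schwarz inequality gives
$$\Bigl(\EE\sum_y\bigl|f(y)-\tfrac1m\bigr|\Bigr)^2\le m\,\EE\sum_yf(y)^2-1+2\beta\le g^{-\eta/2}+\frac1{m-1}+2\beta .$$
The mass omitted from $f$ has expectation $\beta$, and the claim follows.

\emph{The targets.} We define an injection $\tau$ from the second ends of the $s$ loops to the outputs of $\pi^d$ that were free when the group began. We use a step-by-step coupling in the manner of \cite{Mar}. Given the history before the $i$th string and $\tau(1),\dots,\tau(i-1)$, let $\tau(i)$ be uniform among the values not yet taken by $\tau$. Couple it with $y_i$, using fresh randomness, so that they agree as often as possible.

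If $e_i$ is the expected number of disagreements in the first $i$ steps, then $e_i\le e_{i-1}+1/\lambda+e_{i-1}/s$. Hence $e_s=O(s/\lambda)$. By construction, $\tau$ is a uniform injection, even given $\sigma_0,\dots,\sigma_{d-1}$ and everything known before the group began.

\emph{Building $X_0$.} Choose $N$ independent edges, each joining two independent uniformly random sites. Order their $2N$ ends according to a fixed order of the sites, breaking ties at random. The result is a uniform diagram. We use the following order: first the ends of $V$ from last to first, then the ends of $Y$ from first to last.

There are at most $2rQJ$ maps $\sigma$ and $\tau$ altogether. Reserve a batch of $\lfloor N/(2rQJ)\rfloor$ edges for each. A batch has no edge between two given disjoint sets of $u$ and $u'$ sites with probability at most $e^{-\rho uu'}$, where
$$\rho s=\Omega\Bigl(\frac{N}{rJ}\cdot\frac{s}{(rJp)^2}\Bigr)=\Omega\Bigl(\frac{T}{r^3J^3}\Bigr)\ge(\log g)^{1/4}.$$

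Here is a way to obtain a uniform injection from a batch. Let the domain have $b$ sites, where $s\le b\le p$. Choose a uniform set of $b$ sites in the target. Choose uniformly a largest matching between the two sets among the edges of the batch, and extend it uniformly to a bijection. By symmetry the result is uniform.

If the matching misses at least $b/\lambda$ sites of the domain, then by Hall's theorem there are subsets of the two sides, with sizes adding up to at least $b+b/\lambda$, that are joined by no edge. Let $v\ge b/\lambda$ be the smaller size. The larger set has at least $b/2$ elements and omits at most $v$. So this event has probability at most
$$\sum_{v\ge b/\lambda}2(e\lambda)^{2v}e^{-\rho bv/2}\le1/\lambda .$$
Thus the expected number of pairs of the injection that are not edges is $O(p/\lambda)$.

We use this procedure in reverse. After each group, we draw the batch for each of its maps from its conditional law given that map. This reveals nothing further about the $\pi^j$. Each map is uniform given $X_1,\dots,X_J$ and the earlier maps and batches. So the batches have the right law, and they are independent of each other and of $X_1,\dots,X_J$. We draw the remaining edges independently. This defines $X_0$.

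\emph{Drawing $Y^-$.} Call a loop of $Y$ \emph{good} if $y_i=\tau(i)$ and all the pairs of the maps $\sigma$ and $\tau$ that it uses are edges of their batches. Each missing pair spoils at most one loop. So the expected number of loops that are not good is $O(rJp/\lambda)=\tO(N/\lambda)$. Let $Y^-$ consist of the good loops.

For each good loop, its string and the final edge from $\tau$ form a path that alternates between bands of $X_0$ and bands of $V$. No site is visited twice. In the vertex disk of $VX_0$, join each visited end of $V$ to the end of $X_0$ used at that site. By our order of the sites, these connections are nested, and hence disjoint. The ends used at the sites of $Y$ come after all of them, in the order of $Y$, and we join these to the base point.

This draws $Y^-$ in $S(VX_0)$ using each band at most once. By Lemma~\ref{lem:extract}, $VX_0\sim Y^-U'$. By (i), rule (c) and an edit, $X_1\cdots X_JX_0\sim_KVX_0U''$. Here $U'$ and $U''$ are reduced, and the lemma follows.
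\end{proof}

\subsection{Proof of the main estimate}

Let $N$ be the largest even integer with $(J+1)\lambda N\le n$. Remove $O(J\lambda)$ loops from $W$, and split it into $J+1$ reduced diagrams with $\lambda N$ loops each. Apply Lemma~\ref{lem:random} to them independently. For each $i\le\lambda$, the $i$th diagrams of these $J+1$ families are independent and uniform. An edit brings them next to each other.

By Lemma~\ref{lem:split}, $Y\sim Y_1\cdots Y_\lambda$ at size $n$, with
$$|Y_i|\le|Y|/\lambda+2\le(3-4\eta)JN\log K/\log g .$$
Apply Lemma~\ref{lem:steer} to $Y_i$ and the $i$th diagrams. By linearity of expectation, the expected total number of missing loops is $\tO(N)=\tO(n/\lambda)$. No independence between different values of $i$ is needed for this.

By Markov's inequality, there is an outcome in which all the applications of Lemma~\ref{lem:random} succeed and $\tO(n/\lambda)$ loops are missing. Rule (c), followed by an edit that restores these loops and reorders the factors, gives $W\sim_KY_1\cdots Y_\lambda U\sim YU$ with $U$ reduced. By rule (d), we can adjust $U$ to have exactly $n-|Y|$ loops. \qed

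\section{Turning a surface into a double}

\subsection{Working from both ends}

The main estimate is reversible. Read forwards, it splits a prescribed factor off a given diagram. Read backwards, it absorbs a given factor into a prescribed diagram. We use both readings.

\begin{proposition}\label{prop:mirror}
Let $W$ be reduced of genus $h$, where $g/\lambda\le h\le g$. There is a reduced diagram $M$ with $h-\tO(g/\lambda)\le|M|\le h$ such that $WH^\kappa\to_DM\overline M$, with $\kappa=\tO(g/\lambda)$ and $D\le g^{1/6+\varepsilon}$.
\end{proposition}

\begin{proof}
Let $R=\lceil\log g/((6-10\eta)\log K)\rceil$. The main estimate lets us prescribe a fraction $1/(2R)$ of a diagram. Let $u$ be the largest even integer with $4R^2u\lambda\le2h$. After removing $O(R^2\lambda)$ loops, we have $W\sim A_0^1\cdots A_0^\lambda$, with each factor reduced and $|A_0^i|=4R^2u$.

We construct reduced diagrams of sizes
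$$|A_t^i|=2R(2R-t)u,\quad|B_t^i|=2Rtu,\quad|Y_t^i|=(2R-t)u,\quad|Z_t^i|=tu,$$
such that $B_R^i=\overline{A_R^i}$ and, for $0\le t<R$ and $1\le i\le\lambda$,
\begin{align}
A_t^i&\sim_KY_t^{i-1}\,Z_t^i\,A_{t+1}^i,\label{eq:fwd}\\
B_{t+1}^i&\sim_KZ_t^{i-1}\,Y_t^i\,B_t^i.\label{eq:bwd}
\end{align}
Choose the $Y_t^0$ and $Z_t^0$ arbitrarily, and suppose that the diagrams with index $i-1$ are known. For $t=0,\dots,R-1$ in turn, apply the main estimate to $A_t^i$ and $Y_t^{i-1}$, and split the remainder by Lemma~\ref{lem:split}. This gives \eqref{eq:fwd}, and it defines $B_R^i$. Then for $t=R-1,\dots,0$ in turn, apply the main estimate to $B_{t+1}^i$ and $Z_t^{i-1}$, and split the remainder. This gives \eqref{eq:bwd}. In each case the prescribed factor is at most a fraction $1/(2R)$ of the whole, which has at least $2Ru\ge g/\lambda^3$ loops.

Let $C_{t+1}^i$ be the right side of \eqref{eq:bwd}, and let $C_0^i=B_0^i$ be empty. Put $W_t=\prod_iA_t^iC_t^i$, so that $W\sim W_0$. Applying \eqref{eq:fwd} and \eqref{eq:bwd} to all the factors at once, we get, at size $g$,
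$$W_t\ \sim_K\ \prod_{i=1}^\lambda Y_t^{i-1}Z_t^iA_{t+1}^iB_t^i\ \sim\ \prod_{i=1}^\lambda A_{t+1}^iZ_t^{i-1}Y_t^iB_t^i=W_{t+1}.$$
The second relation is an $O(g/\lambda)$-edit. It deletes $Y_t^0$ and $Z_t^\lambda$, reorders the factors, and inserts $Y_t^\lambda$ and $Z_t^0$. Finally,
$$W_R\sim_K\prod_iA_R^iB_R^i\sim M\overline M,\qquad M=A_R^1\cdots A_R^\lambda .$$
Composing these steps uses $\tO(Rg/\lambda)=\tO(g/\lambda)$ handles. Since $\lambda=K^{o(1)}$, it gives
$$D\le(K\lambda^{O(1)})^{R+2}=g^{1/(6-10\eta)+o(1)}\le g^{1/6+\varepsilon}.\qedhere$$
\end{proof}

\subsection{Removing what is left over}

The complement of the double has small genus, but it has been stretched. We cancel it against a mirror image built from unused handles. What then remains is both small and short.

\begin{proposition}\label{prop:cut}
Let $W$ be as in Proposition~\ref{prop:mirror}, and let $\kappa=\lceil g/\sqrt\lambda\rceil$. Then $S(WH^\kappa)$ contains disjoint curves of total length $O(g^{7/6+2\varepsilon})$ and, disjoint from them, a graph $\Gamma$ of genus at most $\kappa$ and length $O(\kappa)$. These curves, together with any cut system of $\Gamma$, form a cut system of $WH^\kappa$.
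\end{proposition}

\begin{proof}
Take $M$ from Proposition~\ref{prop:mirror}. The double of $S(M)$ is cut into disks by each of the following two graphs. The first consists of $M$, its mirror image, and an edge joining them. The second consists of $M$ and, for each loop $b_i$ of $M$, the double $a_i$ of an arc across its band. After blowing up, the two graphs can be drawn with $O(g)$ crossings.

By Lemma~\ref{lem:change}, $M\overline M\sim M^*$ at size $g$. Here $M^*$ is obtained from $M$ by adding loops $a_i$, whose ends lie immediately on either side of the first end of $b_i$. Hence $WH^{\kappa_0}\to_DM^*$, with $\kappa_0=\tO(g/\lambda)$ and $D=g^{1/6+2\varepsilon}$.

In $S(WH^{\kappa_0})$, push each $a_i$ off the base point across the end of $b_i$. We get disjoint circles $a_i$, and the loop $b_i$ crosses $a_i$ once and misses the others. Cutting along these circles leaves a connected surface $S'$ of genus $h+\kappa_0-|M|=\tO(g/\lambda)$.

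Both sides of $a_i$ can be reached from the base point along $b_i$. Every point of $S'$ can be joined to the base point or to some $a_i$ by a path of length at most $1$. So every point of $S'$ is within length $O(D)$ of the base point. Triangulate $S'$ with edges of length at most $1$. As in \cite{EW}, take a tree of shortest paths from the base point, extend it to a reduced subgraph of full genus, and contract the tree. This gives a reduced diagram $\Lambda$ drawn in $S'$, of the same genus as $S'$, whose loops have length $O(D)$.

The diagram $\overline\Lambda$ is an $\tO(g/\lambda)$-edit of the empty diagram. By Lemma~\ref{lem:edit}, it can be drawn in $S(H^{\kappa-\kappa_0})$ with loops of length $\tO(1)$. Let $\Gamma$ be its complement there, given by Lemma~\ref{lem:comp} and chosen to omit the edge of $\partial\NN$ at the base point. It has length $O(\kappa)$.

Now join the two surfaces at their base points. Connect each loop of $\Lambda$ to its mirror image by nested arcs. This gives $|\Lambda|$ disjoint circles of length $O(D)$. They are independent in homology, so they form a cut system of the reduced diagram $\Lambda\overline\Lambda$. The genera of the disjoint graphs $\Lambda\overline\Lambda$ and $\Gamma$ add up to that of $S(WH^\kappa)$ cut along the $a_i$. So the $a_i$ and the new circles are the required curves.
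\end{proof}

\section{From diagrams to pants decompositions}

\subsection{Cut systems}

\begin{theorem}\label{thm:cut}
Let $\alpha=1/6+3\varepsilon$. There is a constant $C$ such that every ribbon graph of genus $g$, with nonnegative edge lengths adding up to $L$, has a cut system of length at most $Cg^\alpha L$.
\end{theorem}

We use the ball-growing decomposition \cite{Awe}. From a graph with $e$ edges, and for $0<\delta<1$, one can delete at most $\delta e$ edges so that every component has radius $O(\delta^{-1}\log e)$. To do so, grow a ball until the number of edges leaving it is at most $\delta$ times the number inside, remove it, and repeat.

\begin{proof}
We argue by induction on $g$, and we may assume that the graph $G$ is connected and reduced. If $g\ge1$, then $G$ contains a reduced subgraph of genus one. Taking a cycle in this subgraph and applying Lemma~\ref{lem:comp} repeatedly, we get a cut system of length at most $3^gL$. This handles any bounded range of $g$.

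For large $g$, take the core, blow it up, and subdivide it. We get a graph of degree at most three with at most $7g$ edges, each of length at most $L/g$. So it is enough to give these edges length $1$ and find a cut system of length at most $Cg^{1+\alpha}$. Fix a constant $A$ with $A^\alpha\ge200$. Call a connected graph \emph{small} if its genus is at most $g/A$, and \emph{large} otherwise.

Delete at most $g/(2A)$ edges so that all components have radius $O(\log g)$. At most $A$ of them are large. In each large component $F$ we do the following.

\emph{Finding handles.} We find $\lceil g/\lambda^{1/3}\rceil$ disjoint reduced subgraphs of $F$, each of genus one and with $O(\log g)$ edges. Indeed, removing the vertices of those already found leaves genus more than $g/(2A)$. Ball growing then gives a subgraph of positive genus and radius $O(\log g)$. In it we take two edges that are interlaced around a tree of shortest paths, together with the tree paths joining their ends.

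Let $\NN$ be a neighborhood of these handles, and let $F_1=(F\setminus\NN)\cup\partial\NN$. This graph has degree at most three and genus $\gen(F)-o(g)$. Its radius and edge lengths are $\tO(1)$. Join each handle by an edge to a vertex on its boundary circle. Let $B\subset F_1$ be a tree of shortest paths from a root to these vertices. It has $o(g)$ vertices.

\emph{Separating the handles from the rest.} Remove the vertices of $B$ from $F_1$. Delete at most $g/(4A^2)$ more edges so that all components have radius $\tO(1)$. If no component is large, we keep the components and are done with $F$.

Otherwise, join each large component to the root by a shortest path in $F_1$. The union $P$ of these paths has $\tO(1)$ edges. Using edges of $P$, connect $B$ and trees of shortest paths in the large components into one tree, of diameter $\tO(1)$. The rest of this tree is attached to $B$ in only $\tO(1)$ places. So, as we go around the tree, we pass at least $\kappa=\lceil g/\sqrt\lambda\rceil$ handles in a row without meeting any large component.

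The tree, these $\kappa$ handles, and reduced subgraphs of full genus in the large components that contain their trees together form a reduced graph $U$. It has a diagram of the form $WH^\kappa$, whose loops have length $\tO(1)$, with $W$ reduced of genus at least $g/A$. We keep $U$, and we keep the small components with the vertices of $P$ removed. These graphs are disjoint and have total length at most $3|F|$. Their total genus is at least $\gen(F)-g/(4A^2)-o(g)$.

\emph{Conclusion.} We now have disjoint graphs in $S(G)$, of total length at most $21g$ and total genus at least $g-g/A$. At most $A$ of them are graphs $U$, and the rest are small. Pass to reduced subgraphs. Lemma~\ref{lem:comp} supplies one more small graph, of length at most $49g$, which brings the total genus to $g$.

Apply Proposition~\ref{prop:cut} to each $U$. It gives curves of total length $\tO(g^{7/6+2\varepsilon})$ and a small graph of length $o(g)$. All the small graphs together have length at most $100g$. By induction, $G$ has a cut system of length at most
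$$\tO(g^{7/6+2\varepsilon})+C(g/A)^\alpha\cdot100g\le(1+C/2)\,g^{1+\alpha}.$$
This holds for $g$ above a threshold that does not depend on $C$. We choose $C\ge2$ large enough to cover the remaining genera.
\end{proof}

\subsection{Proof of the theorems}

The following lemma uses the halving argument of \cite{BPS}.

\begin{lemma}\label{lem:planar}
Let $G$ be connected, with genus $h$, with $b$ faces and with total length $L$. Suppose that it has a cut system of length $\ell$. Then $S(G)$ can be cut into disks, annuli and pairs of pants by disjoint curves whose total length, including $\partial S(G)$, is $O((L+\ell)\log(1+h+b))$.
\end{lemma}

\begin{proof}
Cutting along the cut system gives a planar surface with $2h+b$ boundary circles. The pieces of $G$ and parallel copies of these circles contain a tree of length $O(L+\ell)$, which we extend to have one leaf on each circle. Going around the tree from leaf to leaf gives disjoint arcs that join the circles in a chain.

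For an interval of the chain, take the boundary of a neighborhood of its circles and arcs. Do this for the two halves of the chain, then for their halves, and so on. There are $O(\log(1+h+b))$ levels, each of total length $O(L+\ell)$. Each complementary piece is planar with at most three boundary circles.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:hyp} and \ref{thm:gen}]
For a surface made of $N$ triangles, let $G$ be a connected reduced subgraph of full genus in the $1$-skeleton. It has length $L=O(N)$, and its complement is a disk.

For a Riemannian surface of area $A$, we construct $G$ using the hyperbolic metric in the same conformal class. Fix a small absolute constant $\delta$. The points of hyperbolic injectivity radius less than $10\delta$ form a disjoint union of annuli. In the rest of the surface, choose a maximal $\delta$-separated set. It has $O(g)$ points, and the balls of radius $2\delta$ around them have bounded overlap. Let $A_i$ be the Riemannian area of the $i$th ball.

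Integrating over the radius and using the Cauchy--Schwarz inequality, we find a concentric circle, of hyperbolic radius between $\delta$ and $2\delta$, whose Riemannian length is $O(A_i^{1/2})$. We choose these circles in general position and let $G$ be their union. It has $O(g)$ edges and total length
$$L=O\Bigl(\sum A_i^{1/2}\Bigr)=O\bigl((gA)^{1/2}\bigr).$$
Each complementary region lies in one of the balls or in one of the annuli.

In both cases, identify $S(G)$ with a very thin neighborhood of $G$. Apply Theorem~\ref{thm:cut} and Lemma~\ref{lem:planar} to each component. We get disjoint curves of total length $O(Lg^{1/6+3\varepsilon}\log g)$. Each complementary piece is a disk, an annulus or a pair of pants, or is contained in an embedded disk or annulus. In every case, an essential simple closed curve of the surface that lies in the piece is isotopic to one of its boundary curves. So the essential curves of our family, after removing parallel copies, form a pants decomposition.

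Since $\varepsilon$ was arbitrary, this proves Theorem~\ref{thm:gen}, and with it Theorem~\ref{thm:hyp}.
\end{proof}

\end{document}
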